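\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fur}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Fourier integral operators without factorization]{Boundedness of Fourier integral operators without the smooth factorization condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the loss of derivatives of a Fourier integral operator of H\"ormander's type on the spaces $\Fur L^p$, $1\leq p\leq\infty$, for every smooth non-degenerate real phase $\Phi(x,\eta)$. If the Hessian of $\Phi$ with respect to $x$ has rank at most $r$ on the support of the symbol, then operators of order $-r|1/2-1/p|$ are bounded. This order is optimal whenever the operator is elliptic at a point where the rank equals $r$. No fibration, constant rank or analyticity assumption is made. The same kernel estimate removes the smooth factorization condition from the $L^p$ theorem of Seeger, Sogge and Stein.
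\end{abstract}

\maketitle

\section{Introduction}

Let $\Fur L^p(\R^d)$, $1\leq p\leq\infty$, be the space of temperate distributions with $\|f\|_{\Fur L^p}=\|\hat f\|_{L^p}<\infty$, where $\hat f(\eta)=\int e^{-2\pi i x\eta}f(x)\,dx$. We study the action on this space of the Fourier integral operator (FIO)
\begin{equation}\label{FIO}
Tf(x)=\int e^{2\pi i\Phi(x,\eta)}\sigma(x,\eta)\hat f(\eta)\,d\eta .
\end{equation}
The standing hypotheses are those of Nicola \cite{nicola}. The symbol is compactly supported in $x$ and belongs to $S^m_{1,0}$, that is,
$|\partial_x^\alpha\partial_\eta^\beta\sigma|\leq C_{\alpha,\beta}\langle\eta\rangle^{m-|\beta|}$.
The phase is real, smooth and positively homogeneous of degree $1$ in $\eta$ on an open conic set $\Lambda\subset\R^d\times(\R^d\setminus\{0\})$. This set contains the closed conic subset of $\R^d\times(\R^d\setminus\{0\})$ generated by $\supp\sigma$, and
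\begin{equation}\label{nondeg}
\det\partial^2_{x,\eta}\Phi\neq0\quad\text{on }\Lambda .
\end{equation}

Cordero, Nicola and Rodino \cite{cnr} proved that $T$ is bounded on $\Fur L^p(\R^d)_{\rm comp}$ if $m\leq-d|1/2-1/p|$. For phases linear in $x$ there is no loss \cite{rstt}. Nicola \cite{nicola} obtained the intermediate thresholds $-r|1/2-1/p|$ under a \emph{spatial smooth factorization condition}: locally, $\nabla_x\Phi(\cdot,\eta)$ must be constant on the fibers of a smooth fibration by affine planes of codimension $r$, depending smoothly on $\eta$. Complex phases have recently been considered in \cite{coo}, again under this condition.

The factorization condition implies $\rank d_x^2\Phi\leq r$, and is a real restriction where the rank drops. It is modeled on a hypothesis in the $L^p$ theory of Seeger, Sogge and Stein \cite{sss}. Whether that hypothesis can be replaced by the bound on the rank is a known open problem, see \cite{nicola}. Ruzhansky \cite{ruz-survey,ruz-book,ruz-open} studied it in depth. For analytic phases he showed that the singularities of the fibration are removable when the dimension or the rank is small, and that they do occur otherwise.

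Our main result is that the rank alone determines the threshold.

\begin{theorem}\label{main}
Let $\sigma$ and $\Phi$ be as above, $0\leq r\leq d$ and $1\leq p\leq\infty$.

{\rm (i)} Suppose that $\rank d_x^2\Phi(x,\eta)\leq r$ for all $(x,\eta)\in\supp\sigma$, $\eta\neq0$. If
\begin{equation}\label{soglia}
m\leq-r\left|\frac12-\frac1p\right|,
\end{equation}
then $T$ extends to a bounded operator on $\Fur L^p(\R^d)$.

{\rm (ii)} Suppose that $\rank d^2_x\Phi(x_0,\eta_0)=r$, and that $|\sigma(x,\eta)|\gtrsim|\eta|^m$ for large $|\eta|$ in a conic neighborhood of $(x_0,\eta_0)$. If, for every ball $B$, we have $\|Tf\|_{\Fur L^p}\leq C_B\|f\|_{\Fur L^p}$ for $f\in C_0^\infty(B)$, then \eqref{soglia} holds.
\end{theorem}

Thus, for any given phase, all the operators of order $m$ are bounded if and only if \eqref{soglia} holds with $r=\max_\Lambda\rank d_x^2\Phi$.

The gain over \cite{nicola} can be large. Let $d\geq3$, write $x=(x',x_d)$, $\eta=(\eta',\eta_d)$, and consider the following phase, of a type used by Ruzhansky in the $L^p$ theory:
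\[
\Phi(x,\eta)=x\eta+\frac{(x'\eta')^2}{\eta_d},\qquad |x|<1,\quad |\eta'|<c\,\eta_d ,
\]
with $c$ small. Here $d_x^2\Phi$ has rank at most $1$. For $\eta'\neq0$ the fibers of any admissible fibration are orthogonal to $(\eta',0)$. Letting $\eta'\to0$ from all directions, we see that at $\eta'=0$ they must be parallel to the $x_d$-axis. Hence \cite{nicola} gives the order $-(d-1)|1/2-1/p|$, whereas the sharp order is $-|1/2-1/p|$.

The method also settles the original problem in $L^p$.

\begin{theorem}\label{lp}
Let $X,Y$ be smooth $d$-dimensional manifolds. Let $\mathcal C\subset(T^*X\setminus0)\times(T^*Y\setminus0)$ be a homogeneous canonical relation which is locally the graph of a canonical transformation. Suppose that the projection $\mathcal C\to X\times Y$ has rank at most $d+r$ everywhere, where $0\leq r\leq d-1$. If $1<p<\infty$ and \eqref{soglia} holds, then every $T\in I^m(X,Y;\mathcal C)$ is continuous from $L^p_{\rm comp}(Y)$ to $L^p_{\rm loc}(X)$.
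\end{theorem}

For the operator \eqref{FIO} the hypothesis reads $\rank d^2_\eta\Phi\leq r$. The order is sharp for elliptic operators when the rank $d+r$ is attained \cite{ruz-sharp}. Throughout the paper, phases are real and symbols are of type $(1,0)$.

Both theorems rest on the estimate
\begin{equation}\label{wiener}
\|a\,e^{i\lambda\phi}\|_{\Fur L^1}\lesssim\lambda^{r/2},\qquad\lambda\geq1,
\end{equation}
for smooth real $\phi$ with $\rank\phi''\leq r$, and on a refinement of it. We make no attempt to extend the fibration across its singularities. Where the minors of order $r$ of $\phi''$ are not too small, we use coordinates adapted to the fibers. Their Jacobian is a polynomial along each fiber, and this yields bounds which do not deteriorate as the minors decrease. The rest of the Fourier transform is concentrated on a set of small measure, where Plancherel's theorem suffices. To prove this concentration we replace $\phi$ by its Taylor polynomials and deform the contour into $\C^d$, controlling its volume by semialgebraic geometry.

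Several ingredients come from earlier work. The dyadic scheme for Theorem \ref{main} follows \cite{nicola}, and the Hardy space argument for Theorem \ref{lp} is that of \cite{sss}. A splitting into degenerate and non-degenerate parts was used by Tao \cite{tao}. The structure of the fibers goes back to Hartman and Nirenberg \cite{hn}, and our volume estimates are variants of Yomdin's quantitative Sard theorem \cite{yc}. Deformation along a gradient flow is the classical saddle point method (see \cite{pham}). Semialgebraic geometry was used to obtain uniform bounds for oscillatory integrals, in a different way, in \cite{bgzz}.

\medskip\noindent{\bf Notation.} The symbol $A\lesssim B$ means $A\leq CB$, with $C$ independent of the asymptotic parameters and uniform when phases and amplitudes vary in bounded sets. Open balls are denoted by $B_R(x_0)$, and $B_R=B_R(0)$. The closed $\delta$-neighborhood of $S$ in $\R^d$ is $N_\delta(S)$. We fix $\psi_0\in C_0^\infty(B_2)$ equal to $1$ on $B_1$, and set $\psi(\eta)=\psi_0(\eta)-\psi_0(2\eta)$ and $\psi_j(\eta)=\psi(2^{-j}\eta)$ for $j\geq1$.

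\section{Preliminary results on polynomial phases and affine fibrations}

The \emph{complexity} of a semialgebraic set, or of the graph of a map, is a bound for the ambient dimension and for the number and degrees of the polynomials which define it. The size of the coefficients plays no role. We use the following known facts, in which all bounds depend only on the complexity of the data.

\begin{itemize}
\item[(S1)] A semialgebraic surjection onto a subset of $\R^d$ has a semialgebraic section of bounded complexity. This section is $C^1$ on an open semialgebraic subset of full measure and bounded complexity \cite{bcr,yc}.
\item[(S2)] A semialgebraic set has a bounded number of connected components. If it has dimension $k$ and lies in a fixed ball, then its $k$-dimensional Hausdorff measure is bounded \cite{yc}. By the first assertion and the area formula, a semialgebraic $C^1$ map $f:U\subset\R^d\to\R^d$ with $|f_i|\leq M_i$ satisfies $\int_U|\det f'|\lesssim M_1\cdots M_d$.
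\item[(S3)] Let $X$ be a compact semialgebraic set with closed semialgebraic subsets $Y,B$. There is a semialgebraic homeomorphism $h:|\cK|\to X$ of bounded complexity under which $Y,B$ correspond to subcomplexes $\cK_Y,\cK_B$. The triple of simplicial complexes $(\cK,\cK_Y,\cK_B)$ belongs to a finite list. This follows from Hardt's triviality theorem and the triangulation theorem \cite[Theorems 9.3.2 and 9.2.1]{bcr}.
\item[(S4)] Stokes' formula holds for smooth forms and continuous semialgebraic singular simplices (\cite{huber}; see also \cite[Section 3]{hltv}).
\end{itemize}

The first lemma is a non-stationary phase estimate which requires no upper bound on the derivatives of the phase.

\begin{lemma}\label{contour}
Let $P$ be a real polynomial on $\R^d$ of degree at most $D$. Suppose that $|\nabla P(z)|\geq R\geq1$ for all $z\in\C^d$ with $|z|\leq2$. Then, for $a\in C_0^\infty(B_1)$ and $N\geq1$,
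\[
\Big|\int e^{iP(x)}a(x)\,dx\Big|\leq C_{d,D,N}\,R^{-N}\|a\|_{C^{2N+1}} .
\]
\end{lemma}

\begin{proof}
Let $\kappa=R^{-1/2}/4$ and $B=\{x\in\R^d:|x|\leq3/2\}$, and put
\begin{align*}
X&=\{z\in\C^d:\ |z|\leq2,\ |\im z|\leq\kappa,\ \im P(z)\geq0\},\\
Y&=\{z\in X:\ \im P(z)\geq\kappa R\ \text{ or }\ |\re z|\geq1\}.
\end{align*}
The real gradient of $\im P$ has length $|\nabla P|\geq R$, and $\im P=0$ on $B$. Move $B$ along this gradient with unit speed for time $\kappa$. Then $B$ stays in $X$, its boundary stays in $Y$, and at the final time all of $B$ lies in $Y$. Hence the fundamental class of $(B,\partial B)$ vanishes in $H_d(X,Y)$.

Triangulate as in (S3), and let $[B]$ be the sum of the coherently oriented $d$-simplices of $\cK_B$. We obtain
\[
[B]=\partial\Gamma+\Gamma',
\]
with a $(d+1)$-chain $\Gamma$ of $\cK$ and a $d$-chain $\Gamma'$ of $\cK_Y$. Only finitely many triples of complexes occur, so these chains can be chosen from a finite list depending only on $d$ and $D$. By (S2), the volumes of $h(\Gamma)$ and $h(\Gamma')$, counted with multiplicity, are bounded in terms of $d$ and $D$.

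Now set
\[
\tilde a(x+iy)=\sum_{|\alpha|\leq2N}\frac{\partial^\alpha a(x)}{\alpha!}(iy)^\alpha,\qquad
\omega=e^{iP}\tilde a\,dz_1\wedge\dots\wedge dz_d .
\]
On $X$ we have $|d\omega|\lesssim|\bar\partial\tilde a|\lesssim\kappa^{2N}\|a\|_{C^{2N+1}}$. On $Y$ we have $|\omega|\lesssim e^{-\kappa R}\|a\|_{C^{2N}}$, because $\tilde a=0$ where $|\re z|\geq1$. By (S4),
$\int_B\omega=\int_{h(\Gamma)}d\omega+\int_{h(\Gamma')}\omega$, and the lemma follows.
\end{proof}

\begin{lemma}\label{volume}
Let $G:\C^d\to\C^d$ be a polynomial map of degree at most $D$, and let $A\subset\{|z|\leq2\}$ be a compact semialgebraic set of complexity at most $D$. Let $m_k$ bound the minors of order $k$ of $G'$ on $A$, with $m_0=1$. Then, for $0<\delta\leq\rho\leq\infty$ and $x_0\in\R^d$,
\[
\big|\{x\in\R^d:\ |x-x_0|<\rho,\ \dist(x,G(A))\leq\delta\}\big|
\leq C_{d,D}\sum_{k=0}^d\delta^{d-k}\min(\rho^k,m_k).
\]
\end{lemma}

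\begin{proof}
By (S1), on an open subset $U$ of full measure of this set we can write $x=G(z(x))+\delta w(x)$. Here $z(x)\in A$, $w(x)\in\C^d$, $|w(x)|\leq1$, and $z,w$ are $C^1$ semialgebraic maps of bounded complexity. Hence
\[
dx_1\wedge\dots\wedge dx_d=\sum_{I\subset\{1,\dots,d\}}\pm\,\delta^{d-|I|}\,d(G\circ z)_I\wedge dw_{I^c}.
\]
Let $|I|=k$. Since $|G\circ z-x_0|\leq2\rho$, taking real and imaginary parts and using (S2) gives $\int_U|d(G\circ z)_I\wedge dw_{I^c}|\lesssim\rho^k$. On the other hand, $G$ is holomorphic, so
$d(G\circ z)_I=\sum_{|I'|=k}\det G'_{II'}(z)\,dz_{I'}$. By (S2) again, the same integral is $\lesssim m_k$.
\end{proof}

For the rest of this section, and in Theorem \ref{kernel} below, $C_0\geq10$ is a large constant depending only on $d$, and we assume:
\begin{equation}\label{hyp}
\begin{gathered}
1\leq r\leq d-1,\quad \phi\text{ is real and varies in a bounded subset of }C^\infty(\overline{B_{C_0}}),\\
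H:=\phi''\text{ has rank at most $r$ everywhere in }B_{C_0}.
\end{gathered}
\end{equation}

Given $0<\ell\leq1$ and an integer $D$, cover $\overline{B_1}$ by $O(\ell^{-d})$ balls $B_{\ell/2}(\theta_\nu)$, with $\theta_\nu\in\overline{B_1}$, whose doubles have bounded overlap. Let $P_\nu$ be the Taylor polynomial of $\phi$ of degree $D+1$ at $\theta_\nu$, and put
\[
G_\nu(z)=\nabla P_\nu(\theta_\nu+\ell z),\qquad z\in\C^d .
\]
For real $|z|\leq2$ we have $G_\nu'(z)=\ell H(\theta_\nu+\ell z)+O(\ell^{D})$. All norms on polynomials of bounded degree are equivalent. Therefore, on the \emph{complex} ball $|z|\leq2$,
\begin{equation}\label{minors}
G_\nu'=O(1),\quad\text{and the minors of $G'_\nu$ of order greater than $r$ are }O(\ell^D).
\end{equation}

For $\mu\geq0$, let $S_\mu$ be the image under $\nabla\phi$ of the set of those $\theta\in\overline{B_1}$ at which all minors of $H$ of order $r$ have modulus at most $\mu$.

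\begin{lemma}\label{sard}
For $\epsilon>0$ and $0<\rho\leq1$ we have $|N_\rho(S_\mu)|\lesssim_\epsilon\rho^{d-r-\epsilon}(\mu+\rho)$.
\end{lemma}

\begin{proof}
Take $\ell=\rho^{\epsilon/d}$ and an integer $D\geq d^2/\epsilon$, so that $\ell^D\leq\rho^d$. Let $A_\nu$ be the set of real $z$ with $|z|\leq1$ at which the minors of $G_\nu'$ of order $r$ have modulus at most $\mu+C\rho$. For large $C$, the set $N_\rho(S_\mu)$ is contained in $\bigcup_\nu N_{C\rho}(G_\nu(A_\nu))$. By \eqref{minors} and Lemma \ref{volume}, applied without restriction to a ball, each of these $O(\rho^{-\epsilon})$ sets has measure $\lesssim\rho^{d-r}(\mu+\rho)$.
\end{proof}

Let $\cR$ be the open subset of $B_{C_0}$ where $\rank H=r$. For $\theta\in\cR$ we call $(\theta+\ker H(\theta))\cap B_{C_0}$ the \emph{fiber} through $\theta$. The following lemma is classical \cite{hn}.

\begin{lemma}\label{fibers}
Every fiber is contained in $\cR$, and $\nabla\phi$ and $\ker H$ are constant on it. In particular, two fibers are equal or disjoint.
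\end{lemma}

\begin{proof}
Near a point of $\cR$, the map $\nabla\phi$ is a submersion onto an $r$-dimensional manifold $\Sigma$. Since $H$ is symmetric, the tangent space $\ker H(\theta)$ to the level set through $\theta$ equals $(T_{\nabla\phi(\theta)}\Sigma)^\perp$. It is therefore constant along the level set, which is thus locally affine. Consequently $\nabla\phi$ and $\ker H$ are constant along every segment in $\cR$ which starts in a direction of $\ker H$.

Let $v$ be a smooth section of $\ker H$ near $\theta_0\in\cR$. Suppose that $\theta_s=\theta_0+sv(\theta_0)\in\cR$ for $0\leq s<s_0$, and that $\theta_{s_0}\in B_{C_0}$. For each $s<s_0$ we have $\nabla\phi(\theta+sv(\theta))=\nabla\phi(\theta)$ for $\theta$ near $\theta_0$. Differentiating gives $H(\theta_s)(\Id+sv'(\theta_0))=H(\theta_0)$. Letting $s\to s_0$, we conclude that $\theta_{s_0}\in\cR$.
\end{proof}

\begin{lemma}\label{recip}
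Let $g\in C^N([-2,2])$ be the reciprocal of a polynomial of degree at most $r$. Then $\max|g|\leq C(\min|g|)^{N/(N+r)}$, where $C$ depends only on $r$, $N$ and a bound for $\|g\|_{C^N}$.
\end{lemma}

\begin{proof}
Let $\mu=\min|g|=|g(t_0)|$. We may assume $\mu<1$. In a subinterval of length $h\leq1$, take $N+r$ points with spacing $h'=h/(N+r)$. At least $N$ of them have distance at least $h'/2$ from all the complex roots $z$ of $1/g$. At such a point $t$ we have $|t_0-z|\leq(1+8/h')|t-z|$ for every root, so $|g(t)|\lesssim h^{-r}\mu$. Lagrange interpolation at these $N$ points gives $|g|\lesssim h^{-r}\mu+h^N$ on the subinterval. Choose $h=\mu^{1/(N+r)}$.
\end{proof}

\section{The kernel estimate}

\begin{theorem}\label{kernel}
Assume \eqref{hyp}, and let $a$ vary in a set of functions in $C_0^\infty(B_1)$ with uniformly bounded derivatives of each order. Put $S=\nabla\phi(\overline{B_1})$ and
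\[
F(x)=\lambda^{d-r/2}\int e^{i\lambda(\phi(\theta)-x\theta)}a(\theta)\,d\theta .
\]
There is $c=c(d)>0$ such that, for $\lambda\geq1$ and $0<\delta\leq1$,
\begin{gather}
\|F\|_{L^1}\lesssim1,\label{k1}\\
\int_{\R^d\setminus N_\delta(S)}|F(x)|\,dx\lesssim(\lambda\delta)^{-1}+\lambda^{-c},\label{k2}\\
|N_\delta(S)|\lesssim\delta^{d-r}.\label{k3}
\end{gather}
\end{theorem}

\begin{proof}
We begin with \eqref{k3}. Lemma \ref{sard} gives $|N_\delta(S_0)|\lesssim\delta^{d-r}$. If $\theta\in\cR\cap\overline{B_1}$, then $|\nabla\phi-\nabla\phi(\theta)|\leq C\delta$ on the $\delta$-neighborhood of the unit disc centered at $\theta$ in its fiber. This neighborhood lies in $\overline{B_3}$ and has measure $\gtrsim\delta^r$. Hence a $3C\delta$-separated subset of $\nabla\phi(\cR\cap\overline{B_1})$ has $O(\delta^{-r})$ points, and \eqref{k3} follows.

For \eqref{k1} and \eqref{k2} we may assume that $\lambda$ is large. Let $\Omega$ be a fixed ball of radius larger than $2\sup|\nabla\phi|+1$, centered at the origin. Integration by parts gives $|F(x)|\lesssim\lambda^{-1}|x|^{-d-1}$ outside $\Omega$. From now on, therefore, $x\in\Omega$.

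\medskip\noindent{\bf Coordinates adapted to the fibers.}
On $\cR$, let $\Delta$ be the product of the non-zero eigenvalues of $H$, which is the sum of its principal minors of order $r$. Let the columns of the $d\times r$ matrix $V$ be corresponding orthonormal eigenvectors. For $I,I'\subset\{1,\dots,d\}$ of cardinality $r$ we have
$\det H_{II'}=\Delta\det V_I\det V_{I'}$.
Thus all these minors are bounded by $|\Delta|$, and the smooth functions
\[
w_I=\det H_{II}/\Delta=(\det V_I)^2
\]
have sum $1$ and depend only on $\ker H$. Let $n=\binom dr$. Take a smooth function $\chi$ which vanishes on $(-\infty,1/(2n)]$ and is positive elsewhere, and set $\kappa_I=\chi(w_I)/\sum_{I'}\chi(w_{I'})$. This is a partition of unity on $\cR$, constant on the fibers.

Fix $I$, say $I=\{1,\dots,r\}$, and split vectors and matrices according to $\R^d=\R^r\times\R^{d-r}$. Where $w_I>1/(4n)$ we have $\ker H=\{(At,t):t\in\R^{d-r}\}$, with
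\[
A=-H_{11}^{-1}H_{12}=-(V_I^T)^{-1}V_{I^c}^T,\qquad \|A\|\leq C_1:=2^{1+d/2}.
\]
We take $C_0=10(1+C_1)$. Let $U$ be the open set of $u\in\R^r$ such that $|u|<3+C_1$, $(u,0)\in\cR$ and $w_I(u,0)>1/(4n)$. Writing $A(u)$ for the value of $A$ at $(u,0)$, define
\[
\Theta(u,t)=(u+A(u)t,\,t),\qquad u\in U,\quad|t|<3 .
\]
By Lemma \ref{fibers}, $\Theta$ is injective. Every point of $B_1\cap\cR$ where $\kappa_I\neq0$ has the form $\Theta(u,t)$, with $|u|\leq1+C_1$ and $|t|<1$. Moreover,
\[
\nabla\phi(\Theta(u,t))=\nabla\phi(u,0)=:s(u)=(s_1(u),s_2(u)).
\]
Differentiating the first $r$ components with respect to $u$, we get
\begin{equation}\label{key}
H_{11}(\Theta(u,t))\,W(u,t)=H_{11}(u,0)=\partial_us_1(u),
\end{equation}
where $W=\Id+\partial_u(A(u)t)$. Hence $J=\det W$, which is the Jacobian of $\Theta$, never vanishes, and $\Theta$ is a diffeomorphism onto its range. As a function of $t$, $J$ is a positive polynomial of degree at most $r$, and $J(u,0)=1$.

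Put $\gamma(u)=|\det H_{11}(u,0)|$. By \eqref{key},
\[
g(u,t):=|\det H_{11}(\Theta(u,t))|=\gamma(u)/J(u,t).
\]
The $t$-derivatives of $g$ and of $a\circ\Theta$ are uniformly bounded, since $\|A\|\leq C_1$. Apply Lemma \ref{recip} to $g(u,\cdot)$ on the lines through $t=0$. For every $\epsilon>0$ and $|t|\leq2$ we obtain $g\lesssim_\epsilon\gamma^{1-\epsilon}$ and $\gamma\lesssim_\epsilon g^{1-\epsilon}$. It follows that $\gamma^\epsilon\lesssim_\epsilon J\lesssim_\epsilon\gamma^{-\epsilon}$ for every $\epsilon>0$. Since $J$ is a polynomial of bounded degree in $t$, its $t$-derivatives are also $O_\epsilon(\gamma^{-\epsilon})$. Taking $\epsilon$ small, we conclude that
\begin{equation}\label{doubling}
\sup_{|t|\leq2}g(u,t)\lesssim\gamma(u)^{1/2},\qquad
\|J(u,\cdot)^{1/2}\|_{C^{d+2}(|t|\leq2)}\lesssim\gamma(u)^{-1/2},
\end{equation}
uniformly in $u\in U$.

\medskip\noindent{\bf Splitting the amplitude.}
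Let $\tau=\lambda^{-\epsilon_0}$, where $\epsilon_0=\epsilon_0(d)\in(0,1/2]$ will be fixed below. We call a function \emph{moderate} if its derivatives of each order $k\geq0$ are $O(\tau^{-M})$, with $M$ depending only on $k$ and $d$. The exponent $M$ may change from line to line, but it never depends on $\epsilon_0$.

Where $\gamma\geq\tau/2$, the functions $w_I$, $\kappa_I$, $A$ and $\Theta$ are moderate. So is $W^{-1}=H_{11}(u,0)^{-1}H_{11}(\Theta)$, and therefore so is $\Theta^{-1}$. Take smooth functions $\zeta,\chi_0$ with values in $[0,1]$, such that $\zeta=0$ on $(-\infty,1]$, $\zeta=1$ on $[2,\infty)$, $\chi_0(u)=1$ for $|u|\leq1+C_1$, and $\chi_0(u)=0$ for $|u|\geq2+C_1$. Define
\[
b_I(u)=\kappa_I(u,0)\,\zeta(\gamma(u)/\tau)\,\chi_0(u),\qquad
a_I(\Theta(u,t))=a(\Theta(u,t))\,b_I(u),
\]
with $a_I=0$ outside the range of $\Theta$. The function $b_I$ has compact support in $U$, so $a_I\in C_0^\infty(B_1)$. Both are moderate. Set $a_*=a-\sum_Ia_I$, and write accordingly $F=\sum_IF_I+F_*$.

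Suppose that $a_*(\theta)\neq0$ and $\theta\in\cR$. Then there is $I$ such that $\kappa_I(\theta)\neq0$ and, in the corresponding coordinates, $\gamma(u)<2\tau$. By \eqref{doubling}, $|\Delta(\theta)|\leq2n\,g(u,t)\lesssim\tau^{1/2}$. Hence
\begin{equation}\label{star}
\nabla\phi(\supp a_*)\subset S_\mu,\qquad\mu=C\tau^{1/2}.
\end{equation}

\medskip\noindent{\bf The regular part.}
We claim that on $\Omega$ we have $|F_I|\leq\mathcal M_I+\mathcal E_I$, with non-negative functions satisfying
\begin{equation}\label{regular}
\int_\Omega\big(1+\lambda\dist(x,S)\big)\mathcal M_I\,dx\lesssim1,\qquad
\int_\Omega\mathcal E_I\,dx\lesssim\lambda^{-1}\tau^{-M}.
\end{equation}

Let $\varrho=\tau^{M_0}$, with $M_0=M_0(d)$ large. Split $b_I=\sum_qb_q$ into $O(\varrho^{-r})$ non-negative moderate functions, supported in balls $B_\varrho(u_q)$ with $u_q\in\supp b_I$. If $M_0$ and $\lambda$ are large, then $B_{4\varrho}(u_q)\subset U$, and on this ball
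\[
\gamma\geq\tau/2,\qquad\|H_{11}(u_q,0)^{-1}H_{11}(u,0)-\Id\|\leq1/2 .
\]
Thus $s_1$ is a diffeomorphism there, and its inverse has derivative $O(\tau^{-1})$. The contribution of $b_q$ to $F_I$ is
\[
F_q(x)=\lambda^{d-r/2}\iint e^{i\lambda\Psi(u,t)}\,a(\Theta)\,b_q\,J\,du\,dt,\qquad\Psi=\phi(\Theta)-x\Theta .
\]
With $x=(x_1,x_2)\in\R^r\times\R^{d-r}$, we have
\begin{equation}\label{grad}
\partial_u\Psi=W^T(s_1(u)-x_1).
\end{equation}

If $x_1\notin s_1(B_{2\varrho}(u_q))$, then $|s_1-x_1|\gtrsim\tau\varrho$ on $\supp b_q$. Integrating by parts $d+1$ times in $u$ gives $|F_q(x)|\lesssim\lambda^{-1}\tau^{-M}$.

Otherwise $x_1=s_1(\bar u)$ for a unique $\bar u\in B_{2\varrho}(u_q)$. This is the critical point of $\Psi(\cdot,t)$, and it does not depend on $t$. The Hessian there is $W^TH_{11}(\bar u,0)$, whose determinant has modulus $J\gamma$. Since $\nabla\phi$ is constant on the fiber, the critical value is
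\[
\Psi(\bar u,t)=\phi(\bar u,0)-x_1\bar u+(s_2(\bar u)-x_2)\,t .
\]
The stationary phase formula in $u$, whose remainder is estimated in the Appendix, yields
\begin{equation}\label{sp}
|F_q(x)|=(2\pi)^{r/2}\lambda^{d-r}\Big|\int e^{i\lambda(s_2(\bar u)-x_2)t}\big(\beta(t)+\lambda^{-1}e(t)\big)\,dt\Big|,
\end{equation}
where
\[
\beta(t)=b_q(\bar u)\,\gamma(\bar u)^{-1/2}J(\bar u,t)^{1/2}\,a(\Theta(\bar u,t)),
\]
and $e$ is moderate, uniformly in $x$ and $\lambda$, and supported in $|t|\leq1$.

By \eqref{doubling}, $\|\beta\|_{C^{d+2}}\lesssim b_q(\bar u)/\gamma(\bar u)$. Hence the contribution of $\beta$ is at most a constant times
\[
\lambda^{d-r}\big(1+\lambda|x_2-s_2(\bar u)|\big)^{-d-2}\,b_q(\bar u)/\gamma(\bar u).
\]
It vanishes unless the fiber through $(\bar u,0)$ meets $B_1$. In that case $s(\bar u)\in S$, and so $\dist(x,S)\leq|x_2-s_2(\bar u)|$. Multiply by $1+\lambda\dist(x,S)$, integrate in $x_2$, and then integrate in $x_1$ using $dx_1=\gamma(\bar u)\,d\bar u$. The result is $\lesssim\int b_q$, and $\sum_q\int b_q=\int b_I\lesssim1$.

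In the same way, the contribution of $e$ has $L^1(\Omega)$ norm $O(\lambda^{-1}\tau^{-M})$. There are only $O(\varrho^{-r})$ indices $q$, so \eqref{regular} follows.

\medskip\noindent{\bf The singular part.}
Let $\rho=\lambda^{-1/4}$ and $E=N_\rho(S_\mu)$, with $\mu$ as in \eqref{star}. If $x\in\Omega\setminus E$, then $|\nabla\phi-x|\geq\rho$ on $\supp a_*$. After $2d+2$ integrations by parts,
\begin{equation}\label{far}
|F_*(x)|\lesssim\lambda^d(\lambda\rho^2)^{-2d-2}\tau^{-M}=\lambda^{-1}\tau^{-M},\qquad x\in\Omega\setminus E .
\end{equation}
We now fix $\epsilon_0$ so small that $\lambda^{-1}\tau^{-M}\leq\lambda^{-1/2}$ in \eqref{regular} and \eqref{far}.

On $E$ we estimate the undecomposed function $F$. Let
\[
\epsilon=\frac{\epsilon_0}{4(3d+1)},\qquad\ell=\lambda^{-\epsilon},\qquad\delta_0=\lambda^{-1}\ell^{-2},
\]
and take an integer $D\geq d/\epsilon$, so that $\ell^D\leq\lambda^{-d}$. With $P_\nu$ and $G_\nu$ as in Section 2, set
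\[
E'=\bigcup_\nu\big\{x\in\R^d:\ |x-G_\nu(z)|\leq\delta_0\text{ for some }z\in\C^d,\ |z|\leq2\big\}.
\]

Take a partition of unity $\chi_\nu$ on $B_1$, subordinate to the balls $B_\ell(\theta_\nu)$, with $|\partial^\alpha\chi_\nu|\lesssim\ell^{-|\alpha|}$. After the substitution $\theta=\theta_\nu+\ell z$, the amplitudes $a\chi_\nu e^{i\lambda(\phi-P_\nu)}$ are supported in $B_1$ and have uniformly bounded derivatives of each order. The remaining phase $\lambda(P_\nu(\theta)-x\theta)$ is a real polynomial in $z$, with gradient $\lambda\ell(G_\nu(z)-x)$. If $x\notin E'$, this gradient has length at least $\ell^{-1}$ on the complex ball $|z|\leq2$. By Lemma \ref{contour}, with $N$ large,
\begin{equation}\label{conc}
|F(x)|\lesssim\lambda^d\ell^N\leq\lambda^{-1},\qquad x\notin E'.
\end{equation}

By \eqref{minors} and Lemma \ref{volume}, the set $E'$ meets every ball of radius $\rho$ in a set of measure
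\[
\lesssim\ell^{-d}\big(\rho^r\delta_0^{d-r}+\lambda^{-d}\big)\lesssim\ell^{-3d}\rho^r\lambda^{r-d}.
\]
By Lemma \ref{sard}, and since $\rho\leq\tau^{1/2}$, the set $E$ is covered by
\[
\lesssim\rho^{-d}|N_{2\rho}(S_\mu)|\lesssim\rho^{-r-\epsilon}\tau^{1/2}
\]
such balls. Therefore
\[
|E\cap E'|\lesssim\lambda^{r-d}\lambda^{(3d+1)\epsilon}\tau^{1/2}=\lambda^{r-d}\tau^{1/4}.
\]
Plancherel's theorem gives $\|F\|_{L^2}\lesssim\lambda^{(d-r)/2}$. From the Cauchy--Schwarz inequality and \eqref{conc} we get
\begin{equation}\label{near}
\int_{E\cap\Omega}|F|\,dx\lesssim\tau^{1/8}.
\end{equation}

Use \eqref{near} on $E\cap\Omega$, and \eqref{regular} and \eqref{far} on $\Omega\setminus E$. We find that $|F|$ is bounded on $\Omega$ by $\sum_I\mathcal M_I$ plus a function of $L^1$ norm $O(\lambda^{-\epsilon_0/8})$. The first inequality in \eqref{regular} now gives \eqref{k1} and \eqref{k2}, with $c=\epsilon_0/8$.
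\end{proof}

For \eqref{k1} alone, the rank condition is needed only on the support of the amplitude.

\begin{corollary}\label{cor}
Let $0\leq r\leq d$. Let $a$ vary in a bounded subset of $C_0^\infty(\R^d)$. Let $\phi$ be real, with uniformly bounded derivatives of each order on a neighborhood of $\supp a$ of fixed width, and with $\rank\phi''\leq r$ on $\supp a$. Then \eqref{wiener} holds. Equivalently,
\[
\int\Big|\int e^{i\lambda(\phi(\theta)-x\theta)}a(\theta)\,d\theta\Big|\,dx\lesssim\lambda^{r/2-d},\qquad\lambda\geq1 .
\]
\end{corollary}

\begin{proof}
First note that \eqref{k1} also holds in the two cases excluded in \eqref{hyp}. If $r=0$, then $\phi$ is affine. If $r=d$, apply the Cauchy--Schwarz inequality on $\Omega$ and Plancherel's theorem.

Let $\mathcal O$ be the interior of $\supp a$, so that $a$ vanishes to infinite order outside $\mathcal O$. Take a Whitney partition of unity $\chi_\nu$ on $\mathcal O$, subordinate to balls $B_{\ell_\nu}(\theta_\nu)$ of bounded overlap, with $\ell_\nu=\dist(\theta_\nu,\partial\mathcal O)/(2C_0)$. The phases
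\[
\ell_\nu^{-2}\big(\phi(\theta_\nu+\ell_\nu z)-\phi(\theta_\nu)-\ell_\nu\nabla\phi(\theta_\nu)z\big)
\]
are bounded in $C^\infty(\overline{B_{C_0}})$, and their Hessians have rank at most $r$. The amplitudes $\ell_\nu^{-d}(a\chi_\nu)(\theta_\nu+\ell_\nu z)$ have uniformly bounded derivatives of each order.

The $\Fur L^1$ norm is invariant under modulations and affine changes of variables. Hence
$\|a\chi_\nu e^{i\lambda\phi}\|_{\Fur L^1}\lesssim\ell_\nu^d(1+\lambda\ell_\nu^2)^{r/2}$.
This follows from \eqref{k1} if $\lambda\ell_\nu^2\geq1$, and is trivial otherwise. Finally, $\sum_\nu\ell_\nu^d\lesssim1$.
\end{proof}

\section{Proof of the main result (Theorem \ref{main})}

The operator $\tilde T=\Fur T\Fur^{-1}$ has kernel
\[
K(\xi,\eta)=\int e^{2\pi i(\Phi(x,\eta)-x\xi)}\sigma(x,\eta)\,dx .
\]
Let $\tilde T_j$ be the operator with kernel $K_j(\xi,\eta)=K(\xi,\eta)\psi_j(\eta)$. The $x$-derivatives of $\Phi$ are bounded on $\supp\sigma$ for $0<|\eta|\leq2$, so $K_0=O(\langle\xi\rangle^{-N})$ for every $N$. Thus $\tilde T_0$ is bounded on every $L^p$, whatever $m$ is.

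\medskip\noindent{\bf Estimates of the dyadic pieces.}
Assume the rank hypothesis of (i). For $j\geq1$ and $\lambda=2\pi2^j$ we have $K_j(2^j\xi,2^j\eta)=2^{jm}\cI(\xi,\eta)$, where
\[
\cI(\xi,\eta)=\int e^{i\lambda(\Phi(x,\eta)-x\xi)}a(x,\eta)\,dx,\qquad a(x,\eta)=2^{-jm}\sigma(x,2^j\eta)\psi(\eta).
\]
The amplitudes $a$ form a bounded subset of $C_0^\infty(\Lambda)$, and $\rank d_x^2\Phi\leq r$ on their supports. We claim that
\begin{equation}\label{schur}
\sup_\eta\int|\cI(\xi,\eta)|\,d\xi+\sup_\xi\int|\cI(\xi,\eta)|\,d\eta\lesssim\lambda^{r/2-d}.
\end{equation}
The first term is estimated directly by Corollary \ref{cor}.

For the second term we may assume, by a finite partition of unity, that $a$ is supported in a small neighborhood of a point $(x_0,\eta_0)$. Put
\[
q(\eta)=\tfrac12\langle d_\eta^2\Phi(x_0,\eta_0)\eta,\eta\rangle,\qquad\tilde\Phi=\Phi-q .
\]
Then $d_\eta^2\tilde\Phi(x_0,\eta_0)=0$, so by \eqref{nondeg} the full Hessian of $\tilde\Phi$ is invertible at $(x_0,\eta_0)$. Let $(\xi,y)\mapsto(\bar x,\bar\eta)$ be the local inverse of $\nabla_{x,\eta}\tilde\Phi$, and set $h(\xi,y)=\tilde\Phi(\bar x,\bar\eta)-\bar x\xi-y\bar\eta$.

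Apply stationary phase in $(x,\eta)$ \cite[Theorem 7.7.6]{hormander}, and integrate by parts when there is no critical point near the support of $a$. Uniformly in $\xi$, we obtain
\[
\int e^{-i\lambda(q(\eta)+y\eta)}\cI(\xi,\eta)\,d\eta=\lambda^{-d}e^{i\lambda h(\xi,y)}b(\xi,y)+O\big(\lambda^{-2d}\langle y\rangle^{-d-1}\big).
\]
Here $b$ consists of finitely many terms of the expansion. It stays in a bounded subset of $C_0^\infty$, and $(\bar x,\bar\eta)\in\supp a$ whenever $(\xi,y)\in\supp b$. By Fourier inversion,
\[
|\cI(\xi,\eta)|\lesssim\Big|\int e^{i\lambda(h(\xi,y)+y\eta)}b(\xi,y)\,dy\Big|+\lambda^{-d}.
\]
Now $\nabla_yh=-\bar\eta$. Differentiating $\nabla_x\Phi(\bar x,\bar\eta)=\xi$ with respect to $y$ gives
\[
d_y^2h=-\partial_y\bar\eta=(\partial^2_{x,\eta}\Phi)^{-1}\,d_x^2\Phi\;\partial_y\bar x .
\]
This matrix has rank at most $r$ on $\supp b$. Since $\cI$ is supported where $|\eta|\leq2$, Corollary \ref{cor} completes the proof of \eqref{schur}.

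By \eqref{schur}, $\tilde T_j$ has norm $O(2^{j(m+r/2)})$ on $L^1$ and on $L^\infty$. Its norm on $L^2$ is $O(2^{jm})$, by \eqref{nondeg} and the standard $L^2$ estimate \cite[Chapter IX]{stein}. The Riesz--Thorin theorem and \eqref{soglia} give
\begin{equation}\label{dyadic}
\|\tilde T_j\|_{L^p\to L^p}\lesssim2^{j(m+r|1/2-1/p|)}\leq1 .
\end{equation}

\medskip\noindent{\bf Summing the estimates \eqref{dyadic}.}
By Euler's identity and \eqref{nondeg}, $|\nabla_x\Phi(x,\eta)|$ is comparable to $|\eta|$ on $\supp\sigma$. Let $\Omega_j=\{\xi:C^{-1}2^j\leq|\xi|\leq C2^j\}$, with $C$ large. Integration by parts shows that
\begin{equation}\label{offdiag}
|K_j(\xi,\eta)|\lesssim_N(2^j+|\xi|)^{-N},\qquad\xi\notin\Omega_j .
\end{equation}
These parts of the kernels add up to a rapidly decreasing kernel, which defines a bounded operator on $L^p$.

The remaining operator is $f\mapsto\sum_j1_{\Omega_j}\tilde T_j(1_{\Omega_j}f)$. The sets $\Omega_j$ have bounded overlap, so by \eqref{dyadic} its $L^p$ norm is
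\[
\lesssim\big\|\big(\|1_{\Omega_j}f\|_{L^p}\big)_j\big\|_{\ell^p}\lesssim\|f\|_{L^p}.
\]
This holds for all $1\leq p\leq\infty$, and proves (i).

\medskip\noindent{\bf Sharpness.}
Assume the hypotheses of (ii). Since $\tilde T_0$ is bounded, we may suppose that $\sigma=0$ for $|\eta|\leq1$. Take $\chi_1\in C_0^\infty(\R^d)$ equal to $1$ on a large ball. As $\nabla_\eta\Phi$ is bounded on $\supp\sigma$, integration by parts shows that $T(1-\chi_1)$ has kernel in $\mathcal S(\R^{2d})$. Multiplication by a test function is bounded on $\Fur L^p$. Hence
\[
\|Tf\|_{\Fur L^p}\lesssim\|f\|_{\Fur L^p}\quad(f\in\mathcal S),\qquad
\sup_\eta\|T(e^{2\pi i\eta\,\cdot})\|_{\Fur L^p}<\infty .
\]

Let $\chi\in C_0^\infty(\R^d)$ have small support near $x_0$, with $\chi(x_0)=1$. Let $K$ now denote the kernel associated with the symbol $\chi\sigma$. We have $\|\chi g\|_{\Fur L^\infty}\lesssim\|g\|_{\Fur L^p}$ by H\"older's inequality. The two bounds above therefore give
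\begin{equation}\label{nec}
\sup_\eta\|K(\cdot,\eta)\|_{L^p}+\sup_\xi\|K(\xi,\cdot)\|_{L^{p'}}<\infty .
\end{equation}

Let $\Gamma_\lambda$ be the part of a narrow cone around $\eta_0$ where $\lambda\leq|\eta|\leq2\lambda$. Some principal minor of $d_x^2\Phi(x_0,\eta_0)$ of order $r$ is non-zero. By stationary phase in the corresponding $r$ variables, and by Plancherel's theorem, for large $\lambda$ we have
\[
|K(\xi,\eta)|\lesssim\lambda^{m-r/2},\qquad\|K(\cdot,\eta)\|_{L^2}\gtrsim\lambda^m,\qquad\eta\in\Gamma_\lambda .
\]
Integrate the square of the second inequality over $\Gamma_\lambda$. By \eqref{offdiag} the region $|\xi|\geq C\lambda$ is negligible, so there is $\xi$ with $\|K(\xi,\cdot)\|_{L^2(\Gamma_\lambda)}\gtrsim\lambda^m$.

Finally, $\|g\|_{L^s}\geq\|g\|_{L^2}^{2/s}\|g\|_{L^\infty}^{1-2/s}$ for $1\leq s\leq2$. Apply this with $s=\min(p,p')$, taking $g=K(\cdot,\eta)$ if $p\leq2$ and $g=K(\xi,\cdot)1_{\Gamma_\lambda}$ if $p>2$. By \eqref{nec} we get $\lambda^{m+r|1/2-1/p|}\lesssim1$, which is \eqref{soglia}. \qed

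\section{Proof of the $L^p$ estimate (Theorem \ref{lp})}

If $r=0$, the projection has constant rank $d$ and the result is in \cite{sss}. Let $r\geq1$. The hypothesis is invariant under taking adjoints, and the case $p=2$ is classical. So we may assume $1<p<2$ and $m=-r(1/p-1/2)$.

Use a microlocal partition of unity, and apply the standard normal form \cite[Section 25.3]{hormander} to the adjoint. Up to smoothing operators, and in suitable coordinates, we are reduced to a kernel
\[
k(x,y)=\chi(x)\int e^{2\pi i(\Phi(y,\theta)-x\theta)}b(y,\theta)\,d\theta .
\]
Here $\chi\in C_0^\infty(\R^d)$, the phase $\Phi$ is as in the Introduction, and $b\in S^m_{1,0}$ is supported in a small conic set on which $|\theta|$ is large. The projection of the canonical relation is $(y,\theta)\mapsto(\nabla_\theta\Phi,y)$. Hence $\rank d_\theta^2\Phi\leq r$ on a conic neighborhood of $\supp b$.

It suffices to prove that such an operator maps the Hardy space $H^1$ into $L^1$ when $b$ has order $-r/2$, with a bound depending on finitely many seminorms of $b$. Indeed, the theorem then follows from the $L^2$ estimate by analytic interpolation \cite{fs}, applied to the symbols $b\,\langle\theta\rangle^{-m-zr/2}$, $0\leq\re z\leq1$.

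So let $b$ have order $-r/2$, and let $k_j$ be the kernel with symbol $b\psi_j$. Replace $\theta$ by $2^j\theta$ and use a fixed partition of unity in $\theta$, subordinate to finitely many small balls. Then $k_j(\cdot,y)$ is bounded by a finite sum of functions $|F|$ as in Theorem \ref{kernel}, with $\lambda$ comparable to $2^j$. The same is true of $2^{-j}\nabla_yk_j(\cdot,y)$. Let $S_y$ be the image under $\nabla_\theta\Phi(y,\cdot)$ of the union of these closed balls. Uniformly in $y$, we obtain $|N_\delta(S_y)|\lesssim\delta^{d-r}$ and
\begin{equation}\label{kj}
\int|\nabla_yk_j|\,dx\lesssim2^j,\qquad
\int_{\R^d\setminus N_\delta(S_y)}|k_j|\,dx\lesssim(2^j\delta)^{-1}+2^{-cj}.
\end{equation}

We now argue as in \cite{sss}. Let $f$ be an atom: $\supp f\subset B_\delta(y_0)$, $|f|\leq\delta^{-d}$ and $\int f=0$. If $\delta\gtrsim1$, then $\|Tf\|_{L^1}\lesssim\|Tf\|_{L^2}\lesssim1$.

For small $\delta$, put $E=N_{C\delta}(S_{y_0})$, with $C$ so large that $N_\delta(S_y)\subset E$ for $|y-y_0|\leq\delta$. Let $1/s=1/2+r/(2d)$, and note that $s>1$. By the $L^2$ estimate and the Sobolev embedding,
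\[
\|Tf\|_{L^2}\lesssim\|\langle D\rangle^{-r/2}f\|_{L^2}\lesssim\|f\|_{L^s}\lesssim\delta^{-(d-r)/2}.
\]
Since $|E|\lesssim\delta^{d-r}$, this gives $\|Tf\|_{L^1(E)}\lesssim1$.

Outside $E$, use the cancellation of $f$ and the first bound in \eqref{kj} when $2^j\delta\leq1$, and the second bound otherwise:
\[
\|Tf\|_{L^1(\R^d\setminus E)}\lesssim\sum_{2^j\delta\leq1}2^j\delta+\sum_{2^j\delta>1}\big((2^j\delta)^{-1}+2^{-cj}\big)\lesssim1 .
\]
This proves the $H^1\to L^1$ estimate, and with it Theorem \ref{lp}. \qed

\section*{Appendix}

We prove \eqref{sp}, with the notation of Section 3. All bounds are uniform for $x\in\Omega$, $u\in B_{4\varrho}(u_q)$ and $|t|\leq2$.

The function $\Psi$ and the inverse of
\[
Q_0(t)=\partial_u^2\Psi(\bar u,t)=W(\bar u,t)^TH_{11}(\bar u,0)
\]
are moderate, with exponents which do not depend on $M_0$. By \eqref{grad} and Taylor's formula,
\[
\Psi(u,t)=\Psi(\bar u,t)+\tfrac12\langle Q(u,t)(u-\bar u),u-\bar u\rangle,
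\]
where $Q$ is symmetric and moderate, and $Q(\bar u,t)=Q_0(t)$.

If $M_0$ is large, then $Q_0^{-1}Q=\Id+O(\tau^{-M}\varrho)$ is close to the identity. Let $Z$ be its square root, defined by the binomial series. Then $Z^TQ_0=Q_0Z$, and so $Z^TQ_0Z=Q$. The substitution $v=Z(u,t)(u-\bar u)$ has derivative $\Id+O(\tau^{-M}\varrho)$, equal to $\Id$ at $\bar u$. It is therefore a moderate diffeomorphism with moderate inverse. It transforms the phase into $\Psi(\bar u,t)+\frac12\langle Q_0v,v\rangle$, and the amplitude into a moderate function $\tilde b(v,t)$. This function is supported in $|v|\leq1$, $|t|\leq1$, and
\[
\tilde b(0,t)=a(\Theta(\bar u,t))\,b_q(\bar u)\,J(\bar u,t).
\]

By Parseval's formula,
\[
\int e^{i\lambda\langle Q_0v,v\rangle/2}\,\tilde b\,dv
=\Big(\frac{2\pi}{\lambda}\Big)^{r/2}\frac{e^{i\pi\sgn Q_0/4}}{|\det Q_0|^{1/2}}
\int e^{-2\pi^2i\langle Q_0^{-1}\omega,\omega\rangle/\lambda}\,(\Fur_v\tilde b)(\omega,t)\,d\omega .
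\]
The signature of $Q_0(t)$ does not depend on $t$, and $|\det Q_0|=J\gamma$. If the last exponential is replaced by $1$, the integral becomes $\tilde b(0,t)$, and this produces the term $\beta$ in \eqref{sp}. The difference between the exponential and $1$ has $t$-derivatives of order $k\geq0$ which are $O(\lambda^{-1}\tau^{-M}\langle\omega\rangle^{2k+2})$. Moreover $\partial_t^\alpha\Fur_v\tilde b=O(\tau^{-M}\langle\omega\rangle^{-N})$ for every $N$, with $M$ depending on $\alpha$ and $N$. Hence the remainder is $\lambda^{-1}$ times a moderate function of $t$ supported in $|t|\leq1$. This proves \eqref{sp}.

\end{document}
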